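\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\W}{\mathcal W}
\newcommand{\e}{\mathsf e}
\newcommand{\betac}{\beta_{\mathrm c}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newcommand{\bE}{\mathbf E}
\newcommand{\bg}{\mathbf g}
\newcommand{\bphi}{\boldsymbol\varphi}
\newcommand{\pL}{\mathbf p_L}
\newcommand{\pR}{\mathbf p_R}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\inter}{\operatorname{int}}

\title{An exact Ornstein--Zernike equation with optimal decay\\
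for Ising models with infinite-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the ferromagnetic Ising model on $\Zd$ with an exponentially decaying
interaction, at any temperature above the critical one. We prove that its two-point
function solves an exact Ornstein--Zernike equation in which the interaction appears
explicitly and the other kernels decay at any prescribed rate below three times the
inverse correlation length. The factor three is optimal. The no saturation assumption
of Aoun, Ott and Velenik is not needed.

As consequences, the self-energy continues meromorphically up to the three-particle
threshold, the Ornstein--Zernike asymptotics extend to all orders, and, for a natural
family of interactions, we obtain sharp asymptotics in every direction. The proof
uses no coarse-graining. It rests on a lace expansion that converges in the whole
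high-temperature phase.
\end{abstract}

%=====================================================================
\section{Introduction and results}
%=====================================================================

\subsection{Introduction}

Let $G(x)=\langle\sigma_0\sigma_x\rangle$ be the two-point function of the Ising
model on $\Zd$ with exponentially decaying couplings $J_x\geq0$, at an inverse
temperature $\beta<\betac$. Let $\nu$ be its inverse correlation length. Ornstein and
Zernike (OZ) obtained the large-distance behavior of such functions from a convolution
equation, whose kernel they assumed to have the range of the interaction~\cite{OZ}.

For interactions of infinite range, the reference result is due to Aoun, Ott and
Velenik~\cite{AOV}. In a direction $s$ satisfying their \emph{no saturation
assumption} (NSA), they construct a directed random walk with Green function
$G^{\mathrm{RW}}$, and two probability measures $\mathrm p_L,\mathrm p_R$, such that
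\begin{equation}\label{eq:AOV}
\e^{n\nu(s)}G(ns)=(1+O(\e^{-cn}))\,C\,(\mathrm p_L*G^{\mathrm{RW}}*\mathrm p_R)(ns)
=\frac{c_s}{n^{(d-1)/2}}\,(1+o(n^{\varepsilon-1/2})).
\end{equation}
The walk depends on $s$, and nothing is asserted when NSA fails. Moreover, the kernels
of the underlying renewal equation are only known to decay at a rate $(1+c)\nu$, with
an unspecified $c>0$.

We remove these three limitations. We derive one exact equation, valid on all of $\Zd$
and without NSA, in which $1+c$ is replaced by any number smaller than $3$.

\subsection*{A brief history}

Apart from the planar model~\cite{WMTB}, the first rigorous results concerned very
high temperatures~\cite{AbK,PL,BF}. The nonperturbative theory began with the
self-avoiding walk~\cite{CC} and reached finite-range Ising models in~\cite{CIV}; a
genuine renewal structure was extracted in~\cite{OV}. In~\cite{CIV,OV,AOV}, the
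separation of masses comes from a coarse-graining, which does not give its size.

Interactions of infinite range can destroy OZ behavior through the saturation
phenomenon found in~\cite{AIOV}. The saturated regime is studied in~\cite{AOV2} and its
endpoint in~\cite{AK}.

The rate $3\nu$ is suggested by field theory: by spin-flip symmetry, the spin creates
one, three, five, \dots\ particles. Glimm and Jaffe~\cite{GJ1,GJ2} analyzed the region
below the three-particle threshold under a conjectured correlation inequality. The
same rate is visible in the diagrams of the lace expansion~\cite{BS,Sakai,BHH}, whose
convergence requires a small parameter; see~\cite{LS} for recent applications to OZ
decay. In a related direction, the mass spectrum of the near-critical planar model in
a field has just been shown to be discrete below twice the mass~\cite{UG}. We are not
aware of an unconditional result reaching $3\nu$ for all $\beta<\betac$, even for the
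nearest-neighbor model in dimension $3$.

\subsection{Results}

We describe the results informally here and state them precisely in
Section~\ref{sec:main}. Theorem~\ref{thm:main} provides, for every $\varepsilon>0$, two
kernels $A$ and $B$ such that
\begin{equation}\label{eq:intro}
B*G=A+\beta J*A*G,\qquad |A(x)|+|B(x)|\leq C\e^{-(3-\varepsilon)\nu(x)},
\end{equation}
together with the nondegeneracy properties needed to solve this equation. In terms of
Laplace transforms,
\[
\widehat G=\frac1{\Sigma-\beta\widehat J},\qquad\Sigma=\widehat B/\widehat A .
\]
This is the formula for a killed random walk with steps $\beta J$, with the constant
$1$ replaced by a \emph{self-energy} $\Sigma$. The latter is meromorphic in a tube
three times as wide as the domain of convergence of $\widehat G$. In particular,
saturation enters only through the explicit term $\beta\widehat J$.

When $J$ decays fast enough, it follows that the correlation between two hyperplanes
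is a finite sum of exponential terms, up to an error that decays almost three times
faster than the leading term (Corollary~\ref{cor:mero}). The factor $3$ cannot be
increased (Proposition~\ref{prop:optimal}). Under NSA, we replace the error term
in~\eqref{eq:AOV} by a complete expansion in powers of $1/n$ (Theorem~\ref{thm:OZ}).

Our kernels are signed, so~\eqref{eq:intro} is not a coupling with a random walk, and
we treat the Ising model rather than the whole class of path models of~\cite{AOV}. We
also do not exclude poles of $\Sigma$; see Remark~\ref{rem:open}.

\subsection{Illustration}

Take $d\geq2$ and $J_x\propto\rho(x)^{-\alpha}\e^{-\rho(x)}$, where $\rho$ is a smooth
and uniformly convex norm and $\alpha>(d+5)/2$. Theorem~\ref{thm:all} shows that, for
\emph{every} $\beta<\betac$ and \emph{every} direction $s$,
\[
G(ns)=(C+o(1))\,n^{-\kappa}\,\e^{-n\nu(s)}\quad\text{with}\quad
\kappa\in\Bigl\{\frac{d-1}2,\ \alpha-\frac32,\ \alpha-1,\ \alpha\Bigr\}
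\]
(ignoring integer parts). The exponent is determined by the position of $s$ relative
to two vectors, an effective drift and the preferred direction of long edges.

%=====================================================================
\section{Definitions and conventions}\label{sec:def}
%=====================================================================

\subsection{General}

The Euclidean norm is $\|\cdot\|$, and $\delta_0$ is the unit for convolution. For
$f:\Zd\to\mathbb C$ and $z\in\mathbb C^d$, we write
$\widehat f(z)=\sum_xf(x)\e^{z\cdot x}$. The \emph{tube} over $V\subset\Rd$ is
$\{z:\Real z\in V\}$. The constants $c,C>0$ may depend on $d,J,\beta$ and on the
parameters currently fixed.

\subsection{Ising model}

We assume that $J_x=J_{-x}\geq0$, $J_0=0$, $\sum_xJ_x=1$, $J_x\leq C\e^{-c\|x\|}$, and
that the support of $J$ generates $\Zd$. We fix $0<\beta<\betac$ and denote by
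$\langle\cdot\rangle$ the infinite-volume Gibbs state, obtained with free boundary
condition, with couplings $\beta J_{x-y}$ and no field.

We use the Griffiths inequalities (correlations are nonnegative and increase with the
couplings) and the Lebowitz inequality~\cite{Leb}: in any zero-field ferromagnet,
\begin{equation}\label{eq:Leb}
0\leq\langle\sigma_x\sigma_{x'};\sigma_y\sigma_{y'}\rangle\leq
\langle\sigma_x\sigma_y\rangle\langle\sigma_{x'}\sigma_{y'}\rangle
+\langle\sigma_x\sigma_{y'}\rangle\langle\sigma_{x'}\sigma_y\rangle .
\end{equation}
The function $G$ decays exponentially~\cite{ABF,AOV2}. Since $G(x+y)\geq G(x)G(y)$,
the limit $\nu(x)=-\lim_n\frac1n\log G(nx)$ exists, extends to a norm on $\Rd$, and
\begin{equation}\label{eq:apriori}
G(x)\leq\e^{-\nu(x)},\qquad \beta J_x\leq C\tanh(\beta J_x)\leq C\e^{-\nu(x)} .
\end{equation}
Hence any finite convolution of copies of $G$ and $J$ is $O(\e^{-\theta\nu(x)})$, for
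every $\theta<1$.

\subsection{Convexity}

The Wulff shape of a norm $\rho$ is $\W_\rho=\{t:t\cdot x\leq\rho(x)\ \forall x\}$, and
$\W=\W_\nu$. A vector $t\in\partial\W$ is \emph{dual} to $s\in\mathbb S^{d-1}$ if
$t\cdot s=\nu(s)$. The series $\widehat G(t)$ converges for $t\in\inter\W$ and diverges
for $t\notin\W$.

\subsection{Fredholm determinants}\label{sec:Fredholm}

Let $K$ be a bounded measurable kernel on a finite measure space, acting on bounded
measurable functions, and let
\[
\det(1-K)=\sum_{n\geq0}\frac{(-1)^n}{n!}\int\det\bigl[K(a_i,a_j)\bigr]_{i,j=1}^n
\,da_1\cdots da_n .
\]
We use the following classical facts~\cite{Fred}. The series converges uniformly over
uniformly bounded kernels. The determinant is multiplicative. The operator $1-K$ is
surjective if and only if it is invertible, if and only if $\det(1-K)\neq0$.

%=====================================================================
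\section{Main theorems}\label{sec:main}
%=====================================================================

\subsection{Precise statements of the results}

\begin{theorem}[Exact OZ equation]\label{thm:main}
For every $\theta\in(\frac12,1)$, there exist $A,B:\Zd\to\mathbb R$ with
$|A(x)|+|B(x)|\leq C\e^{-3\theta\nu(x)}$ such that
\[
D*G=A,\qquad\text{where }D=B-\beta J*A .
\]
Moreover, the following hold for all $t\in\W$ and $k\in[-\pi,\pi]^d$.
\begin{enumerate}
\item[(i)] $\widehat J(t)<\infty$ and $\widehat A(t)\neq0$.
\item[(ii)] $\widehat D(t+ik)=0$ if and only if $k=0$ and $\widehat G(t)=\infty$.
\item[(iii)] If $t\in\partial\W$, then
$|\widehat G(\lambda t+ik)|\leq C_t/(1-\lambda+\|k\|^2)$ for all
$\lambda\in[\frac12,1)$.
\end{enumerate}
\end{theorem}

Define $\mathsf m>0$ by $\mathsf m\,e_1\in\partial\W$. Write $x=(x_1,x_\perp)$ and, for
$k\in\mathbb R^{d-1}$, set $G_n(k)=\sum_{x_\perp}\e^{ik\cdot x_\perp}G(n,x_\perp)$.

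\begin{corollary}[Continuation up to the three-particle threshold]\label{cor:mero}
The function $\Sigma=1/\widehat G+\beta\widehat J$ extends meromorphically to the tube
over $3\inter\W$, and is holomorphic near every real point $t\in\W$.

Assume in addition that $\widehat J<\infty$ on $3\inter\W$, as is the case when $J$
decays superexponentially. Then, for all $k$ and $\varepsilon>0$, there are finitely
many complex numbers $\zeta_j$ and polynomials $P_j$ such that
\[
G_n(k)=\sum_jP_j(n)\,\zeta_j^{-n}+O\bigl(\e^{-(3-\varepsilon)\mathsf m n}\bigr)
\qquad(n\to\infty).
\]
\end{corollary}

For the nearest-neighbor model, reflection positivity gives
$G_n(k)=\int\e^{-nE}\mu_k(dE)$ for $n\geq1$, with $\mu_k\geq0$. The corollary shows
that, in every dimension and for every $\beta<\betac$, the part of $\mu_k$ below
$3\mathsf m$ consists of isolated atoms.

\begin{proposition}[Optimality]\label{prop:optimal}
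For the nearest-neighbor model on $\mathbb Z^2$ and any $\beta<\betac$, the conclusion
of Theorem~\ref{thm:main} is false for every $\theta>1$.
\end{proposition}

We say that \emph{NSA holds at $s$} if $\widehat J$ is finite in a neighborhood of some
vector dual to $s$. This is the form in which the assumption is used in~\cite{AOV}.

\begin{theorem}[OZ asymptotics to all orders]\label{thm:OZ}
Assume that NSA holds at $s$. There are analytic functions $\Psi_0>0,\Psi_1,\dots$ on a
neighborhood of $s$ in $\mathbb S^{d-1}$ such that, for every $p\geq1$ and uniformly
for $x/\|x\|$ in this neighborhood,
\[
G(x)=\frac{\e^{-\nu(x)}}{\|x\|^{(d-1)/2}}
\Bigl(\sum_{i<p}\Psi_i(x/\|x\|)\,\|x\|^{-i}+O(\|x\|^{-p})\Bigr).
\]
\end{theorem}

We now leave the range of NSA. Let $d\geq2$ and
\begin{equation}\label{eq:family}
J_x\propto\rho(x)^{-\alpha}\e^{-\rho(x)}\quad(x\neq0),\qquad\alpha>(d+5)/2,
\end{equation}
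where the norm $\rho$ is smooth away from $0$, with a Hessian of rank $d-1$. Then
$\W\subset\W_\rho$, and Theorem~\ref{thm:OZ} covers the directions that have a dual
vector in $\inter\W_\rho$. The next result covers all the others. We write
$F=\Sigma-\beta\widehat J$.

\begin{theorem}[Asymptotics without NSA]\label{thm:all}
Assume~\eqref{eq:family}. Let $t$ be dual to $s$, suppose that $t\in\partial\W_\rho$,
and let $s'$ be the outer unit normal of $\W_\rho$ at $t$. There is $C>0$ such that,
for any lattice points $x_n=ns+O(1)$,
\[
G(x_n)=(C+o(1))\,n^{-\kappa}\,\e^{-t\cdot x_n},
\]
where $\kappa$ is as follows. If $\widehat G(t)<\infty$, then $s=s'$ and
$\kappa=\alpha$. If $\widehat G(t)=\infty$, let $v=-\nabla F(t)$. Then $s=av+bs'$ with
$a,b\geq0$, and
\[
\kappa=\begin{cases}
(d-1)/2&\text{if }s=v/\|v\|,\\
\alpha-1&\text{if }s=s'\neq v/\|v\|,\\
\alpha-3/2&\text{otherwise.}
\end{cases}
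\]
\end{theorem}

The case $\widehat G(t)<\infty$ is essentially contained in~\cite{AOV2}, and is
included for completeness.

\begin{remark}\label{rem:open}
If $\Sigma$ had no pole in the tube over $3\inter\W$, the convolution inverse of $G$
would be $-\beta J_x+O(\e^{-(3-\varepsilon)\nu(x)})$. This is the strongest form of the
OZ postulate, and it corresponds to the conjectures of~\cite{GJ1,GJ2}. We do not prove
it. In particular, we do not exclude bound states between $\mathsf m$ and
$3\mathsf m$. Our constants are not uniform as $\beta\uparrow\betac$.
\end{remark}

\subsection{Sketch of the proof and organization of the paper}

\paragraph{Step 1: Path representation.}
In Section~\ref{sec:paths}, we write $G$ as a sum over paths in which a step $y$ has
weight exactly $\beta J_y$. Two vertices at distance $x$ interact with a strength of
roughly $\e^{-2\nu(x)}$.

\paragraph{Step 2: Expansion around a walk with long memory.}
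In Section~\ref{sec:lace}, we cut paths into pieces of length about $N$. Interactions
between consecutive pieces are kept exactly, in an integral operator, and only the
others are expanded. Each of the latter forces an additional piece of length $N$, which
costs $\e^{-cN}$. Thus $N$ supplies the small parameter at any $\beta<\betac$. Three
lines cross every diagram, which gives the rate $3\nu$. The kernels $A$ and $B$ come
from a Fredholm determinant.

\paragraph{Step 3: Renewal structure.}
In Section~\ref{sec:renewal}, we locate the zeros of this determinant over
$\partial\W$. We use a renewal decomposition that requires no mass gap, and hence no
NSA.

\paragraph{Step 4: Proof of the main results.}
Section~\ref{sec:proofs} combines these steps and extracts the asymptotics.

%=====================================================================
\section{Path representation}\label{sec:paths}
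%=====================================================================

We use a version of the random walk representation of Brydges, Fr\"ohlich and
Spencer~\cite{BFS}, which we derive directly.

\subsection{Vertex weights}

An \emph{environment} is a function $\ell:\Zd\to[0,1]$ equal to $1$ outside a finite
set. Let $\langle\cdot\rangle_\ell$ be the Ising state with couplings
$\beta J_{x-y}\ell_x\ell_y$, and set
\[
Z(\ell)=\Bigl\langle\exp\sum_{\{x,y\}}\beta J_{x-y}(\ell_x\ell_y-1)\sigma_x\sigma_y
\Bigr\rangle,\qquad
G_\ell(x,y)=\ell_x\ell_y\langle\sigma_x\sigma_y\rangle_\ell\leq G(y-x).
\]
For $u\in[0,1]$, let $\ell^{x,u}$ be obtained from $\ell$ by multiplying $\ell_x$ by
$u$, and define
\[
w(x,u\mid\ell)=\ell_x^2\,Z(\ell^{x,u})/Z(\ell).
\]

\begin{lemma}\label{lem:w}
The function $Z$ is nondecreasing, and the following hold.
\begin{enumerate}
\item[(W1)] $\e^{-\beta}\leq Z(\ell^{x,u})/Z(\ell)\leq1$. In particular,
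$\e^{-\beta}\ell_x^2\leq w(x,u\mid\ell)\leq1$.
\item[(W2)] If $\ell\leq\ell'$ and $\ell_x=\ell'_x$, then
$w(x,u\mid\ell)\geq w(x,u\mid\ell')$.
\item[(W3)] If $\ell=\ell'$ outside $V$ and $\theta<1$, then
$|w(x,u\mid\ell)-w(x,u\mid\ell')|\leq C_\theta\sum_{y\in V}\e^{-2\theta\nu(x-y)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:logZ}
\log\frac{Z(\ell)}{Z(\ell^{x,u})}=\int_u^1\sum_{x'}\beta J_{x-x'}\,\ell_x\ell_{x'}\,
\langle\sigma_x\sigma_{x'}\rangle_{\ell^{x,r}}\,dr .
\end{equation}
By the Griffiths inequalities, this lies in $[0,\beta]$ and increases with $\ell$. This
proves everything except (W3). For (W3), we change one site $y$ at a time. The case
$y=x$ follows from (W1). For $y\neq x$, by~\eqref{eq:Leb}, the derivative
of~\eqref{eq:logZ} in $\ell_y$ is nonnegative and at most
\[
\bigl[\beta J\,G+\beta^2\,G\,(J*G*J)+\beta^2(J*G)^2\bigr](x-y)
\leq C_\theta\,\e^{-2\theta\nu(x-y)}.\qedhere
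\]
\end{proof}

\subsection{Marked paths}

A \emph{marked path} $\gamma$ consists of vertices $x_0,\dots,x_n$, with $n\geq0$ and
$J_{x_h-x_{h-1}}>0$, and of marks $u_0,\dots,u_n\in[0,1]$. Its displacement is
$X(\gamma)=x_n-x_0$ and its length is $|\gamma|_\nu=\sum_h\nu(x_h-x_{h-1})$.
\emph{Sums over paths always include integration of the marks with respect to Lebesgue
measure.} Let $\ell_{[i,h)}$ be the environment whose value at $y$ is the product of
the $u_j$ with $i\leq j<h$ and $x_j=y$. The weight of $\gamma$ in the environment
$\ell$ is
\[
q(\gamma\mid\ell)=\prod_{h=1}^n\beta J_{x_h-x_{h-1}}
\prod_{h=0}^nw\bigl(x_h,u_h\mid\ell\,\ell_{[0,h)}\bigr),
\]
and $q(\gamma)=q(\gamma\mid1)$.

\begin{lemma}\label{lem:rep}
For every environment, $\sum_{\gamma:x\to y}q(\gamma\mid\ell)=G_\ell(x,y)\leq G(y-x)$.
\end{lemma}

\begin{proof}
The function
$u\mapsto Z(\ell^{x,u})\,\ell_x\,\ell^{x,u}_y\,\langle\sigma_x\sigma_y\rangle_{\ell^{x,u}}$
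vanishes at $u=0$. Indeed, $\sigma_x$ is then decoupled if $y\neq x$, while
$\ell_y^{x,0}=0$ if $y=x$. At $u=1$, it equals $Z(\ell)G_\ell(x,y)$. Integrating its
derivative gives
\[
G_\ell(x,y)=\int_0^1w(x,u\mid\ell)\Bigl[\mathbf 1_{\{x=y\}}
+\sum_{x'}\beta J_{x'-x}\,G_{\ell^{x,u}}(x',y)\Bigr]du .
\]
We iterate this identity. Let $g_n(y)$ be the weight of the $n$-step paths from $x$ to
$y$. All terms are nonnegative, so $\sum_ng_n(y)\leq G(y-x)$. The remainder after $n+1$
iterations is at most $(g_n*\beta J*G)(y)$. This is summable in $n$, and therefore
tends to $0$.
\end{proof}

The \emph{interior weight} $\mathring q(\gamma\mid\ell)$ is defined like
$q(\gamma\mid\ell)$, except that the two endpoints carry neither a mark nor a factor
$w$. It equals $1$ when $n=0$.

\begin{lemma}\label{lem:length}
For every $\theta<1$, there exist $\epsilon\in(0,1)$ and $M\geq1$ such that, for every
environment and every starting point,
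\[
\sum_\gamma\mathring q(\gamma\mid\ell)\,
\e^{\theta\nu(X(\gamma))+\epsilon|\gamma|_\nu}\leq M .
\]
\end{lemma}

\begin{proof}
We first treat $q$. Write $\e^{\epsilon|\gamma|_\nu}$ as the product over the steps $y$
of $1+(\e^{\epsilon\nu(y)}-1)$, expand, and cut the path at the selected steps. Summing
the subpaths from last to first with Lemma~\ref{lem:rep}, we get the bound
$\sum_{j\geq0}\chi^{j+1}\eta^j$, where
\[
\chi=\sum_xG(x)\e^{\theta\nu(x)}<\infty,\qquad
\eta=\sum_y\beta J_y\,\e^{\theta\nu(y)}(\e^{\epsilon\nu(y)}-1).
\]
By~\eqref{eq:apriori}, $\eta\to0$ as $\epsilon\to0$, so the series converges for small
$\epsilon$. To pass to $\mathring q$, we add a first and a last step. Each contributes
$\sum_y\beta J_y\e^{(\theta+\epsilon)\nu(y)}$, which is finite if
$\theta+\epsilon<1$.
\end{proof}

%=====================================================================
\section{Expansion around a walk with long memory}\label{sec:lace}
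%=====================================================================

The expansion below is a lace expansion~\cite{BS}. It is generated by differences of
conditional weights, as in~\cite{HH}, and is matrix-valued, as the non-backtracking
expansion of~\cite{FH}. The new point is that the length of the memory serves as the
large parameter.

We fix $\theta\in(\frac12,1)$, take $\epsilon$ and $M$ from Lemma~\ref{lem:length}, and
fix a finite symmetric set $Y\subset\{y:J_y>0\}$ that generates $\Zd$. We then choose
$N$ and $R$ such that
\begin{equation}\label{eq:N}
4C_\theta M^2\e^{-\epsilon N/2}\leq\tfrac12,\qquad
N\geq10\max_{y\in Y}\nu(y),\qquad R=8N/\epsilon .
\end{equation}
A step $y$ is \emph{long} if $\nu(y)>R$, and \emph{short} otherwise. Accordingly, we
write $J=J^{>}+J^{\leq}$.

\subsection{Blocks, letters and states}

\begin{definition}
A \emph{block} is a marked path $\gamma$ with $|\gamma|_\nu\leq N(1+u_0)$. A
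\emph{letter} is a block $\gamma$ followed by a step $y$ such that
$|\gamma|_\nu+\nu(y)>N(1+u_0)$; the endpoint of this step is not marked. A
\emph{string} is a concatenation of $r\geq0$ letters.
\end{definition}

The threshold depends on the first mark only in order to avoid periodicity. Every
marked path is, in a unique way, a string followed by a block. Every letter has length
larger than $N$. Since $R\geq2N$, \emph{any} block followed by a long step is a letter.
The weight $q$ of a nonempty string is that of its marked path, times $\beta J_y$ for
its last step $y$. The empty string has weight $1$.

The \emph{state space} $\mathcal S$ consists of an atom $\varnothing$ of mass $1$ and
of the letters whose last step is short, translated so as to end at $0$. These have
finitely many shapes, so $\mathcal S$ is a finite measure space. A state $a$ defines an
environment through its marks (the trivial one if $a=\varnothing$), and we write
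$q(\cdot\mid a)$ for the weight of a path or string that starts at $0$ in this
environment. The \emph{final state} of a string is its last letter if its last step is
short, and $\varnothing$ if that step is long. For the empty string, it is $a$.

For $\Real z\in\inter\W$ and bounded $f:\mathcal S\to\mathbb C$, define
\[
\bG(z)f(a)=\sum_{\omega\text{ string}}q(\omega\mid a)\,\e^{z\cdot X(\omega)}
f(\text{final state}),\qquad
\bg(z)(a)=\sum_\gamma q(\gamma\mid a)\,\e^{z\cdot X(\gamma)} .
\]
Let $\ev f=f(\varnothing)$. By Lemma~\ref{lem:rep},
\begin{equation}\label{eq:Gbound}
\ev\,\bg(z)=\widehat G(z),\qquad\|\bg(z)\|_\infty\leq\widehat G(\Real z),\qquad
\|\bG(z)\|\leq1+\beta\widehat J(\Real z)\,\widehat G(\Real z).
\end{equation}

\subsection{The expansion}

Consider a marked path $\gamma$, with vertices $x_0,\dots,x_n$, that follows a state
$a$. We index the marked vertices of $a$ by negative integers. Number the blocks of
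$\gamma$ from $0$ to $r$, and let $b_j$ be the first index of block $j$. Let $m_0$ be
the first index of $a$, with $m_0=0$ if $a=\varnothing$. For $j\geq1$, set
\[
m_j=\begin{cases}b_{j-1}&\text{if the step into }x_{b_j}\text{ is short},\\
b_j&\text{if it is long.}\end{cases}
\]
The indices in $[m_j,b_j)$ form the state in which block $j$ starts. We write
$w_h^i=w(x_h,u_h\mid\ell_{[i,h)})$ for the weight of vertex $h$ when the past is
remembered from index $i$ on. Define
\begin{equation}\label{eq:pi}
\pi(\gamma\mid a)=\prod_{h=1}^n\beta J_{x_h-x_{h-1}}\sum_{p\geq0}\
\sum_{t_1<\dots<t_p}\ \prod_{i=1}^p\bigl(w_{t_i}^{\mu_{i-1}}-w_{t_i}^{\mu_i}\bigr)
\prod_{i=0}^p\ \prod_{t_i<h<t_{i+1}}w_h^{\mu_i}.
\end{equation}
Here $t_0=-1$ and $t_{p+1}=n+1$. For $1\leq i\leq p$, the index $t_i$ lies in a block
$j_i$, and we require $0=j_0<j_1<\dots<j_p=r$. Finally, $\mu_0=m_0$ and
$\mu_i=m_{j_{i-1}+1}$. In particular, $p=0$ occurs only when $r=0$.

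For a path with $r+1$ blocks, we claim that
\begin{equation}\label{eq:resum}
q(\gamma\mid a)=\pi(\gamma\mid a)+\sum_{j<r}\pi(\gamma_{\leq j}\mid a)\;
\beta J_{y_j}\;q(\gamma_{>j}\mid a_{j+1}).
\end{equation}
Here $\gamma_{\leq j}$ and $\gamma_{>j}$ consist of the blocks up to and after $j$, the
step $y_j$ joins them, and $a_{j+1}$ is the state in which block $j+1$ starts. To see
this, use the telescoping identity
\[
\prod_{h\geq b}w_h^{\mu}=\prod_{h\geq b}w_h^{\mu'}+\sum_{t\geq b}\
\prod_{b\leq h<t}w_h^{\mu}\;\bigl(w_t^{\mu}-w_t^{\mu'}\bigr)\prod_{h>t}w_h^{\mu'} .
\]
Apply it first with $(b,\mu,\mu')=(b_1,m_0,m_1)$. Each time an index $t=t_i$ is
selected in a block $j_i<r$, apply it again with
$(b,\mu,\mu')=(b_{j_i+1},\mu_i,m_{j_i+1})$. The terms in which the last selected index
lies in block $j$ give the $j$-th term of~\eqref{eq:resum}. The term with no selected
index gives $j=0$, and those with $j=r$ give $\pi(\gamma\mid a)$.

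\subsection{Convergence}

The factor $3$ comes from the following observation.

\begin{lemma}\label{lem:three}
Let $h_0\leq\dots\leq h_k$ be indices. Let $([s_i,t_i])_i$ be real intervals with
endpoints among the $h_j$, whose union is $[h_0,h_k]$. Then
\[
3\,\nu(x_{h_k}-x_{h_0})\leq\sum_j\nu(x_{h_{j+1}}-x_{h_j})
+2\sum_i\nu(x_{t_i}-x_{s_i}).
\]
\end{lemma}

\begin{proof}
Take a linear form $H$ with $|H|\leq\nu$ and
$H(x_{h_k}-x_{h_0})=\nu(x_{h_k}-x_{h_0})$. Almost every level between $H(x_{h_0})$ and
$H(x_{h_k})$ is crossed an odd number of times by the sequence $(H(x_{h_j}))_j$.
Suppose that it is crossed only once, between $h_j$ and $h_{j+1}$. Some $[s_i,t_i]$
contains $[h_j,h_{j+1}]$, and then $H(x_{s_i})$ and $H(x_{t_i})$ lie on opposite sides
of the level. If such crossings are counted twice, almost every level is thus crossed
at least three times. It remains to integrate over the level.
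\end{proof}

\begin{proposition}\label{prop:lace}
Uniformly in the state $a$ and in the block $\eta$,
\[
\sum_{\omega\ \mathrm{string}}|\pi(\omega\circ\eta\mid a)|\,
\e^{3\theta\nu(X(\omega\circ\eta))}\leq C .
\]
\end{proposition}

\begin{proof}
The term $p=0$ is bounded. Let $p\geq1$, and let $b=b_r$ be the index at which $\omega$
ends. By (W3),
\[
\bigl|w_{t_i}^{\mu_{i-1}}-w_{t_i}^{\mu_i}\bigr|\leq
C_\theta\sum_{\mu_{i-1}\leq s_i<\mu_i}\e^{-2\theta\nu(x_{t_i}-x_{s_i})}.
\]
The vertex $x_{s_1}$ belongs to $a$ or to block $0$, and $x_{t_p}$ belongs to $\eta$.
We bound the factors $w$ in $\eta$ by $1$, discard its steps, and replace $s_1$ by $0$,
$t_p$ by $b$ and $X(\omega\circ\eta)$ by $x_b$. This costs a single factor $C(N,R)$,
independent of $p$. We now have $0=s_1\leq\dots\leq s_p$, $t_1<\dots<t_p=b$ and
$s_i<t_i$. These $2p$ indices cut $\omega$ into $2p-1$ possibly trivial \emph{pieces}
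$\omega_1,\dots,\omega_{2p-1}$.

The intervals $[s_i,t_i]$ cover $[0,b]$, except for gaps $(t_i,s_{i+1})$. Recall that
$s_{i+1}<m_{j_i+1}$. If the step leaving block $j_i$ is short, then
$m_{j_i+1}=b_{j_i}\leq t_i$ and there is no gap. If it is long, the gap lies inside
block $j_i$ and has length at most $2N$. The gaps therefore have total length at most
$(2N/R)|\omega|_\nu=\epsilon|\omega|_\nu/4$. We add them to the family of intervals and
apply Lemma~\ref{lem:three}. Since $|\omega|_\nu\geq pN$, we obtain
\[
\e^{3\theta\nu(x_b)}\prod_{i=1}^p\e^{-2\theta\nu(x_{t_i}-x_{s_i})}
\leq\e^{\epsilon|\omega|_\nu/2}\prod_l\e^{\theta\nu(X(\omega_l))}
\leq\e^{-\epsilon pN/2}\prod_l\e^{\theta\nu(X(\omega_l))+\epsilon|\omega_l|_\nu}.
\]

There are at most $4^p$ ways to interlace the $s_i$ with the $t_i$. Fix one, and bound
by $1$ the factors $w$ at the endpoints of the pieces. Inside a piece that lies between
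$t_i$ and $t_{i+1}$, all vertices have the weights $w^{\mu_i}_h$. The index $\mu_i$
does not exceed the first index of the piece and is determined by the earlier pieces.
The piece thus has weight $\mathring q(\cdot\mid\ell)$, in an environment $\ell$
determined by the path up to its first vertex. We sum the pieces from last to first,
dropping the constraints on each one as we sum it. By Lemma~\ref{lem:length}, each
contributes at most $M$. The terms of order $p$ add up to at most
$C(N,R)\,(4C_\theta M^2\e^{-\epsilon N/2})^p$, which is summable by~\eqref{eq:N}.
\end{proof}

\subsection{The kernels $A$ and $B$}\label{sec:AB}

Define
\[
\bphi(z)(a)=\sum_\gamma\pi(\gamma\mid a)\,\e^{z\cdot X(\gamma)},\qquad
\bK_0(z)f(a)=\sum_{\gamma,y}\pi(\gamma\mid a)\,\beta J_y\,
\e^{z\cdot(X(\gamma)+y)}f(\text{final state}),
\]
where $y$ runs over the short steps that complete the last block of $\gamma$ into a
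letter. By Proposition~\ref{prop:lace}, the function $\bphi$ and the kernel of $\bK_0$
are uniformly bounded and holomorphic in the tube over $3\theta\inter\W$.

A long step can follow any block, leads to the state $\varnothing$, and does not affect
the factor $\pi$ that precedes it. We therefore set
\[
\bK=\bK_0+\beta\widehat{J^>}\;\bphi\otimes\ev .
\]
Summing~\eqref{eq:resum} over strings and over paths gives, for $\Real z\in\inter\W$,
\[
\bG=1+\bK\bG,\qquad\bg=\bphi+\bK\bg .
\]
All the sums converge absolutely, by~\eqref{eq:Gbound} and
Proposition~\ref{prop:lace}. The operator $1-\bK$ is thus surjective. By
Section~\ref{sec:Fredholm}, it is invertible, with
\begin{equation}\label{eq:inverse}
\bG=(1-\bK)^{-1},\qquad\bg=\bG\bphi .
\end{equation}

The determinant $\det(1-\bK_0-\zeta\,\bphi\otimes\ev)$ is affine in $\zeta$. Indeed, in
its series, a term in which two of the $a_i$ equal $\varnothing$ vanishes, and in the
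other terms $\zeta$ appears in at most one column. We can thus define $\widehat A$ and
$\widehat B$ by
\[
\det(1-\bK_0-\zeta\,\bphi\otimes\ev)
=\widehat B-(\zeta+\beta\widehat{J^{\leq}})\,\widehat A .
\]
These functions are bounded, holomorphic and $2\pi i\Zd$-periodic in the tube over
$3\theta\inter\W$, and real at real points. By Cauchy's estimates, they are the
transforms of real kernels with $|A(x)|+|B(x)|\leq C\e^{-3\theta\nu(x)}$. By
construction,
\begin{equation}\label{eq:dets}
\det(1-\bK)=\widehat D,\qquad\det(1-\bK+\bphi\otimes\ev)=\widehat D+\widehat A .
\end{equation}
In the tube over $\inter\W$, we have
$1-\bK+\bphi\otimes\ev=(1-\bK)(1+\bg\otimes\ev)$, and the last factor has determinant
$1+\widehat G$. Hence
\begin{equation}\label{eq:OZ}
\widehat D\neq0\quad\text{and}\quad\widehat D\,\widehat G=\widehat A
\qquad\text{in the tube over }\inter\W .
\end{equation}

%=====================================================================
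\section{Renewal structure}\label{sec:renewal}
%=====================================================================

We fix $t\in\partial\W$ and consider $z=\lambda t+ik$, with $\lambda\in[\frac12,1)$ and
$k\in[-\pi,\pi]^d$. Constants may depend on $t$, but not on $\lambda$, $k$ or the state
$a$. The \emph{height} of a vertex is $H_h=t\cdot x_h$. The \emph{mass} of a set of
paths or strings is the sum of $q\,\e^{\lambda t\cdot X}$ over this set. We cut paths
along hyperplanes, as in~\cite{CC}, and factorize the weights with auxiliary variables,
in the spirit of~\cite{OV} and~\cite[Section~7]{AOV}.

\subsection{Factorization}

Attach a label $\xi_h\in[0,1]$ to each marked vertex with $h\geq0$, and write
$w_h^{m_0}=\int_0^1\mathbf 1_{\{\xi_h\leq w_h^{m_0}\}}\,d\xi_h$. A labeled path or
string is \emph{admissible} if all these indicators equal $1$. From now on, paths and
strings are labeled and admissible.

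\begin{definition}
An index $b=b_j>0$ of a marked vertex is a \emph{renewal} if $H_i<H_b$ for all $i<b$,
including the vertices of $a$, and if $H_h\geq H_b$ and $\xi_h\leq w_h^b$ for all
marked vertices with $h\geq b$.

A nonempty string is \emph{backward-contained} if its endpoint is strictly higher than
all earlier vertices, including those of $a$. It is \emph{forward-contained} if
$a=\varnothing$ and all its marked vertices have height at least $H_0$. It is a
\emph{bridge} if it is both.
\end{definition}

Suppose that $b$ satisfies the two conditions on heights. The vertices before $b$ are
then distinct from the marked vertices from $b$ on, so (W2) gives
\begin{equation}\label{eq:mono}
w_h^b\leq w_h^i\qquad\text{for }i\leq b\leq h .
\end{equation}
Consequently, a backward-contained string followed by a forward-contained string is
admissible and has a renewal at the junction. Conversely, every string splits in this
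way at each of its renewals. By~\eqref{eq:mono} again, the other renewals of the
concatenation are exactly those of the two parts.

We restrict the sum defining $\bG$ to strings without renewal, in four ways. The
operator $\bE(z)$ counts all of them, including the empty string. The function
$\pL(z)$ on $\mathcal S$ counts the backward-contained ones, with $f=1$. The linear
functional $\pR(z)$ counts the forward-contained ones. The scalar $\widehat P(z)$
counts the bridges, with $f=1$. Cutting at all renewals gives
\begin{equation}\label{eq:renewal}
\bG=\bE+U\,\pL\otimes\pR,\qquad U=\sum_{j\geq0}\widehat P^{\,j}.
\end{equation}
The mass of all bridges is $U(\lambda t)-1$. Therefore, by~\eqref{eq:Gbound},
\begin{equation}\label{eq:Uupper}
U(\lambda t)\leq1+\beta\widehat J(\lambda t)\,\widehat G(\lambda t)<\infty,
\qquad\widehat P(\lambda t)<1 .
\end{equation}

\begin{lemma}\label{lem:P}
One has $\widehat J(t)<\infty$ and $|1-\widehat P(z)|\geq c\,(1-\lambda+\|k\|^2)$.
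\end{lemma}

\begin{proof}
The kernel $P$ is nonnegative and supported on $\{t\cdot x>0\}$, so
$\widehat P(t)\leq1$ by monotone convergence. A single step $y$ with $t\cdot y>0$ and
$\nu(y)>2N$ is a bridge without renewal. Hence $P(y)\geq\e^{-\beta}\beta J_y$ for such
$y$, and $\widehat J(t)<\infty$.

Fix $y_*\in Y$ with $t\cdot y_*>0$, and let $y\in Y$ satisfy $t\cdot y\geq0$. Consider
the step $y$ followed by $r$ steps $y_*$. By~\eqref{eq:N}, the total length lies in
$(N,2N)$ for two consecutive values of $r\geq1$. For these, the sequence is a single
letter, and a bridge, for a set of marks of positive measure. The group generated by
the support of $P$ thus contains $y_*$ and $y$, and so it equals $\Zd$. Therefore
\[
\Real\bigl(1-\widehat P(z)\bigr)\geq\sum_xP(x)\bigl(\e^{t\cdot x}
-\e^{\lambda t\cdot x}\cos(k\cdot x)\bigr)\geq c\,(1-\lambda+\|k\|^2).\qedhere
\]
\end{proof}

\subsection{The boundary pieces have bounded mass}

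We need one elementary surgery. Suppose that the last vertex of a marked path has
maximal height, the vertices of $a$ included. Its \emph{completion} is obtained by
appending steps $y_*$ until the last block becomes a letter. This takes at least one
step and at most $1+2N/\nu(y_*)$. The result is a backward-contained string, with no
new renewal. The added vertices have not been visited before, so they have
$w\geq\e^{-\beta}$. Since a string is the completion of a bounded number of paths, the
mass of a set of such paths is at most $C$ times the mass of their completions.

\begin{lemma}\label{lem:bridges}
$\widehat G(\lambda t)\leq C\,U(\lambda t)$.
\end{lemma}

\begin{proof}
Take $a=\varnothing$. Let $h$ be the first index of minimal height, and let $h'$ be the
first index of maximal height among the indices from $h$ on. The part of the path
before $h$ and the part after $h'$ both have $t\cdot X\leq0$. By Lemma~\ref{lem:rep},
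each has mass at most $C_0=1+\beta\sum_xG(x)$, in any environment.

As this bound is a convergent sum that does not involve $\lambda$, there is $h_0$ such
that the initial parts with $h>h_0$ have mass at most $\frac12$. The corresponding
paths contribute at most $\frac12\widehat G(\lambda t)$.

Let now $h\leq h_0$, let $\gamma'$ be the subpath from $h$ to $h'$, and write
$\ell=\ell_{[0,h)}$ and $\ell'=\ell_{[h,h'+1)}$. The ratios of partition functions in
$q(\gamma'\mid\ell)$ multiply to $Z(\ell\ell')/Z(\ell)\leq\e^{\beta h_0}Z(\ell')$, and
the other factors increase with $\ell$. Thus
$q(\gamma'\mid\ell)\leq\e^{\beta h_0}q(\gamma')$. The completion of $\gamma'$ is a
bridge, so $\frac12\widehat G(\lambda t)\leq C_0^2\,\e^{\beta h_0}\,C\,U(\lambda t)$.
\end{proof}

\begin{proposition}\label{prop:bounded}
The norms of $\pL(z)$, $\pR(z)$ and $\bE(z)$ are bounded uniformly in $\lambda$ and
$k$.
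\end{proposition}

\begin{proof}
By positivity, it suffices to take $k=0$ and $f=1$. The backward-contained strings have
mass $\pL(a)\,U$, and the forward-contained ones have mass $U\,\pR1$.
By~\eqref{eq:Gbound} and Lemmas~\ref{lem:P} and~\ref{lem:bridges}, both masses are at
most $CU$. This bounds $\pL$ and $\pR$.

The last step of a string plays no role in the definition of renewals, and has mass at
most $\beta\widehat J(\lambda t)\leq C$. To bound $\bE$, it thus suffices to bound the
mass of the marked paths $\gamma=(x_0,\dots,x_n)$ without renewal. Let $h\geq0$ be the
first index of maximal height in $\gamma$, and let $\gamma'$ be the path stopped at
$h$. We distinguish three cases.

First, suppose that a vertex of $a$ is higher than $x_h$. Then $H_n\leq2N+R$, and these
paths have bounded mass.

Second, suppose that this is not so and that $\gamma'$ has no renewal. Its completion
is counted by $\pL(a)$, and the part after $h$ has mass at most $C_0$. These paths have
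bounded mass as well.

In the remaining case, let $b$ be the first renewal of $\gamma'$. The string before $b$
is counted by $\pL(a)$. Since $b$ is not a renewal of $\gamma$, there is $i>h$ such
that either $H_i<H_b$, or $H_i\geq H_b$ and $w_i^b<\xi_i\leq w_i^{m_0}$. In both
situations, the integral over $\xi_i$ is at most $C\e^{-(H_i-H_b)/4}$. This is trivial
in the first one. In the second, it follows from (W3), because every site $y$ visited
before $b$ satisfies $\nu(x_i-y)\geq H_i-H_b$. We also insert the factor
$\e^{(H_h-H_n)/4}\geq1$. The exponential factors carried by the path after $b$ then
multiply to
\[
\e^{(\lambda-\frac14)(H_h-H_b)}\;\e^{(\lambda-\frac12)(H_i-H_h)}\;
\e^{(\lambda-\frac14)(H_n-H_i)} .
\]
The three coefficients lie in $[0,\frac34]$. By Lemma~\ref{lem:length}, with $\frac34$
in place of $\theta$, the sums over the three pieces $[i,n]$, $[h,i]$ and $[b,h]$ are
bounded.
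\end{proof}

%=====================================================================
\section{Proofs of the main theorems}\label{sec:proofs}
%=====================================================================

\subsection{The Ornstein--Zernike equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The kernels were constructed in Section~\ref{sec:AB}. The identity $D*G=A$, as well as
(i) and (ii) for $t\in\inter\W$, follow from~\eqref{eq:OZ}. Let $t\in\partial\W$. Then
$\widehat J(t)<\infty$ by Lemma~\ref{lem:P}. By~\eqref{eq:renewal}, Lemma~\ref{lem:P}
and Proposition~\ref{prop:bounded},
\[
\|\bG(\lambda t+ik)\|\leq C/(1-\lambda+\|k\|^2).
\]
Since $\widehat G=\ev\,\bG\bphi$, this proves (iii).

As $\lambda\uparrow1$, $\bK(\lambda t+ik)$ converges in norm to $\bK(t+ik)$. A norm
limit of operators with uniformly bounded inverses is invertible.
By~\eqref{eq:inverse} and~\eqref{eq:dets}, we get $\widehat D(t+ik)\neq0$ for $k\neq0$.
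If $\widehat G(t)<\infty$, then~\eqref{eq:Gbound} gives the same conclusion for $k=0$,
and $\widehat A(t)=\widehat D(t)\widehat G(t)\neq0$.

Assume finally that $\widehat G(t)=\infty$. Then $\widehat D(t)=0$ by~\eqref{eq:OZ}. At
$z=\lambda t$,
\[
(1-\bK+\bphi\otimes\ev)^{-1}
=\frac{(1+\ev\,\bG\bphi)\,\bG-(\bG\bphi)\otimes(\ev\,\bG)}{1+\widehat G}.
\]
Insert~\eqref{eq:renewal} in the numerator. The terms in $U^2$ cancel, because
$\pL\otimes\pR$ has rank one. The numerator therefore has norm at most $CU$, which is
at most $C(1+\widehat G)$ by~\eqref{eq:Uupper}. The inverses remain bounded as
$\lambda\uparrow1$, and~\eqref{eq:dets} yields
$\widehat A(t)=\widehat D(t)+\widehat A(t)\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mero}]
For each $\theta$, the function $\widehat B/\widehat A$ is meromorphic in the tube over
$3\theta\inter\W$, holomorphic near the real points of $\W$, and equal to $\Sigma$ near
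$0$. These continuations agree with each other, which proves the first claim.

Under the additional assumption, consider
$\sum_nG_n(k)\zeta^n=(\widehat A/\widehat D)(\log\zeta,ik)$. The denominator does not
vanish on $|\zeta|=1$, so this function is meromorphic for
$1\leq|\zeta|<\e^{3\theta\mathsf m}$. We take $3\theta>3-\varepsilon$ and move the
contour in Cauchy's formula to a pole-free circle of radius at least
$\e^{(3-\varepsilon)\mathsf m}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:optimal}]
The form factor expansion of the planar model~\cite{WMTB,Palmer} gives, for $n\geq1$,
\[
G_n(0)=\sum_{p\text{ odd}}\ \int_{k_1+\dots+k_p=0\ (\mathrm{mod}\ 2\pi)}
f_p(k)\,\e^{-n(E(k_1)+\dots+E(k_p))}\,dk .
\]
Here $f_p\geq0$, $f_3>0$ almost everywhere, and $E$ is analytic and nonconstant, with
minimum $E(0)=\mathsf m$. The term $p=3$ gives $\mu_0$ a nonatomic part that charges
every interval $(3\mathsf m,3\mathsf m+\varepsilon)$. If Theorem~\ref{thm:main} held
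with some $\theta>1$, the preceding proof would show that
$\int\zeta(\e^E-\zeta)^{-1}\mu_0(dE)$ is meromorphic near $\zeta=\e^{3\mathsf m}$. This
contradicts the Stieltjes inversion formula.
\end{proof}

\subsection{Local structure of the pole}

Recall that $F=\Sigma-\beta\widehat J=\widehat D/\widehat A$.

\begin{lemma}\label{lem:pole}
Let $t\in\partial\W$.
\begin{enumerate}
\item[(a)] If $\widehat J$ is finite near $t$, then $\widehat G(t)=\infty$, that is,
$F(t)=0$.
\item[(b)] Assume that $F(t)=0$ and $\sum_x\|x\|^2J_x\e^{t\cdot x}<\infty$. Let
$v=-\nabla F(t)$, and let $Q$ be the quadratic form of $-\nabla^2F(t)$. Then
$v\cdot t>0$, and $Q$ is positive definite on $v^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise, by Theorem~\ref{thm:main}(ii), $\widehat A/\widehat D$ is holomorphic in
the tube over a neighborhood of $t$. Its Laurent series $\widehat G$ then converges at
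points outside $\W$, which is impossible.

(b) By Theorem~\ref{thm:main}(iii), $F(\lambda t)\geq c(1-\lambda)$, so $v\cdot t>0$.
For a unit vector $k\perp v$ and $r\geq0$, the same bound gives, as $\delta\to0$,
\[
c\,\delta^2\leq\bigl|F\bigl((1-r\delta^2)t+i\delta k\bigr)\bigr|
=\delta^2\,\bigl|r\,v\cdot t+\tfrac12Q(k)\bigr|+o(\delta^2).
\]
Thus $r\,v\cdot t+\frac12Q(k)\neq0$ for every $r\geq0$, which forces $Q(k)>0$.
\end{proof}

\subsection{Asymptotics under NSA}

\begin{proof}[Proof of Theorem~\ref{thm:OZ}]
Let $t_0$ be a vector dual to $s$ near which $\widehat J$ is finite. By
Lemma~\ref{lem:pole}, near $t_0$, the boundary $\partial\W$ is contained in the
analytic hypersurface $\{F=0\}$. Both are radial graphs, so they coincide there. This
hypersurface has positive curvature. Hence the vector $t$ dual to $x/\|x\|$ depends
analytically on this direction near $s$, and $v(t)=-\nabla F(t)$ is a positive multiple
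of $x$.

We may assume that $v_1(t_0)>0$. Near $t_0$, the complex zeros of $F$ form a graph
$z_1=\psi(z_\perp)$, and $\Real\psi(t_\perp+ik)\geq t_1+c\|k\|^2$ for small
$k\in\mathbb R^{d-1}$. By Theorem~\ref{thm:main}(ii) and compactness, these are the
only zeros of $\widehat D$, modulo $2\pi i\Zd$, whose real part is close to $t_0$.

Write $G(x)$ by Fourier inversion on $\Real z=t-\varepsilon e_1$, and fix a small
$\delta>0$. For each transverse frequency $k$, move the contour in $z_1$ slightly to
the right of $t_1$. We cross the pole when $\|k\|\leq\delta$, and stop at
$\Real z_1=t_1+c\delta^2/2$ otherwise. With $z(k)=(\psi(t_\perp+ik),t_\perp+ik)$, we
obtain
\[
\e^{\nu(x)}G(x)=\int_{\|k\|\leq\delta}
\frac{\e^{-(z(k)-t)\cdot x}}{-\partial_1F(z(k))}\,\frac{dk}{(2\pi)^{d-1}}
+O(\e^{-c\|x\|}).
\]
The phase $(z(k)-t)\cdot x/\|x\|$ is analytic, has a critical point at $k=0$ with a
real Hessian, and has real part at least $c\|k\|^2$. Laplace's method gives the
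expansion, with coefficients that are analytic in the direction. Odd powers of
$\|x\|^{-1/2}$ vanish by parity, and $\Psi_0>0$ since $v_1>0$.
\end{proof}

\subsection{Asymptotics without NSA}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Set $g(x)=\e^{t\cdot x}G(x)$, $j(x)=\beta J_x\e^{t\cdot x}$ and
$\alpha'=\alpha-\frac{d+1}2>2$. The assumptions on $\rho$ give
\begin{equation}\label{eq:j}
j(x)\leq C\|x\|^{-\alpha}
\exp\Bigl(-c\|x\|\,\bigl\|\tfrac{x}{\|x\|}-s'\bigr\|^2\Bigr),
\qquad\text{hence}\qquad\sum_{\|x\|>L}j(x)\leq CL^{-\alpha'} .
\end{equation}
These bounds are uniform in $t\in\partial\W_\rho$. By convexity, the second one holds
on all of $\W_\rho$, so $\widehat J$ is of class $C^2$ there.

\medskip\noindent\emph{Step 1: Position of $s$.}
Suppose that $\widehat G(t)=\infty$, and let $y$ satisfy $y\cdot v<0$ and
$y\cdot s'<0$. Note that $-t$ is such a vector. For small $\varepsilon$, the segment
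from $(1-\varepsilon)t$ to $t+\varepsilon y$ lies in $\inter\W_\rho\cap\{F>0\}$. By
Lemma~\ref{lem:pole}(a), it does not meet $\partial\W$. Thus $t+\varepsilon y\in\W$,
and $y\cdot s\leq0$. Farkas' lemma gives $s=av+bs'$ with $a,b\geq0$. If
$\widehat G(t)<\infty$, then $F(t)>0$ and the condition $y\cdot v<0$ is not needed, so
$s=s'$.

\medskip\noindent\emph{Step 2: A convolution algebra.}
We argue as in~\cite{CNW}. Let $\mathcal B$ be the space of functions $f$ with finite
norm $\|f\|_{\mathcal B}=\|f\|_1+\sup_x\|x\|^\alpha|f(x)|$, such that $n^\alpha f(y_n)$
has a common limit $\Lambda(f)$ along all sequences $y_n=ns'+O(1)$. It is complete. It
contains $j$, its reflection and all rapidly decaying functions. By dominated
convergence, it is an algebra, with
\[
\Lambda(f*f')=\Lambda(f)\,\widehat{f'}(0)+\widehat f(0)\,\Lambda(f').
\]
Moreover, $\|f^{*r}\|_{\mathcal B}\leq r^{\alpha+1}\|f\|_1^{r-1}\|f\|_{\mathcal B}$.
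Suppose that $f\in\mathcal B$ and that $\widehat f(ik)$ never vanishes. Wiener's lemma
provides a finitely supported $f'$ with $\|\delta_0-f*f'\|_1<1$, and a Neumann series
shows that $f$ is invertible in $\mathcal B$.

If $\widehat G(t)<\infty$, this applies to $\e^{t\cdot x}D(x)$. Hence $g\in\mathcal B$,
and applying $\Lambda$ to the OZ equation gives
$\Lambda(g)=\widehat G(t)^2\Lambda(j)>0$. This settles that case.

From now on, $\widehat G(t)=\infty$. Theorem~\ref{thm:main}(iii) and Taylor's formula
give $|F(\lambda t+ik)|\geq c(|v\cdot k|+\|k\|^2)$ for small $k$ and $1-\lambda$. The
reciprocal of this bound is integrable, since $d\geq2$. Letting $\lambda\uparrow1$, we
see that $g$ is the inverse Fourier transform of $(\widehat A/\widehat D)(t+ik)$.

Let $\chi$ be a smooth cutoff with small support, equal to $1$ near $k=0$. Let
$\chi_1\geq0$ be smooth, positive at $0$ and supported in $\{\chi=1\}$. Then
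\[
(1-\chi)\,\widehat A/\widehat D
=(1-\chi)\,\widehat A\,\overline{\widehat D}\big/\bigl(|\widehat D|^2+\chi_1\bigr)
\]
is the transform of an element of $\mathcal B$. Its contribution to $g(x_n)$ is
$O(n^{-\alpha})$, which is negligible in all three cases.

\medskip\noindent\emph{Step 3: A compound Poisson representation.}
For $y_0\in\Zd$, we have
\[
\Phi(k):=\e^{ik\cdot y_0}F(t+ik)=-iv\cdot k+\tfrac12Q'(k)+o(\|k\|^2),\qquad
Q'(k)=Q(k)+2(y_0\cdot k)(v\cdot k).
\]
By Lemma~\ref{lem:pole}(b), $Q'$ is positive definite if $y_0$ is a lattice point
closest to a large multiple of $v$. As in~\cite{LS}, we write
$1/\Phi=\int_0^\infty\e^{-\tau\Phi}d\tau$. The partial integrals are dominated by
$2/|\Phi|$, so
\[
g(x_n)=\int_0^\infty p_\tau(x)\,d\tau+O(n^{-\alpha}),\qquad
p_\tau(x)=\int\chi(k)\,\e^{-\tau\Phi(k)-ik\cdot x}\,\frac{dk}{(2\pi)^d},
\]
where $x=x_n-y_0=ns+O(1)$.

Let $\varpi(y)=j(y-y_0)\mathbf 1_{\{\|y\|>R_0\}}$, and write
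$\Phi(k)=\Phi_0(k)+\sum_y\varpi(y)(1-\e^{ik\cdot y})$. The function $\Phi_0$ is
analytic near $0$, because $\Sigma$ is. We take $R_0$ large, and then the support of
$\chi$ small, so that $\Real\Phi_0\geq c\|k\|^2$ on this support. Then $p_\tau$ is the
convolution of the compound Poisson law of intensity $\tau\varpi$ with a signed kernel
of total mass $1$. By integration by parts, this kernel is bounded at $y$ by
\[
C_r(1+\tau)^{-d/2}\bigl(1+\|y-\tau v_0\|/\sqrt{1+\tau}\bigr)^{-r}
\quad\text{for every }r,\qquad v_0=v-\sum_yy\,\varpi(y).
\]

\medskip\noindent\emph{Step 4: Big jumps.}
Set $T=n+\tau$ and $L=T^{1-\delta}$, with $\delta>0$ small. Let $\varpi^L$ be the
restriction of $\varpi$ to $\{\|y\|>L\}$, and let $p_\tau^L$ be $p_\tau$ with these
jumps suppressed. By~\eqref{eq:j}, $\tau\sum_y\|y\|\varpi^L(y)\to0$ as $n\to\infty$,
uniformly in $\tau$. Expanding in the number of big jumps gives
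\begin{equation}\label{eq:jumps}
p_\tau=(1+o(1))\bigl(p_\tau^L+\tau\,p_\tau^L*\varpi^L\bigr)
+O(\tau^2L^{-\alpha-\alpha'}).
\end{equation}
Since $\alpha'>2$, the last term integrates to $o(n^{1-\alpha})$ if $\delta$ is small.

Fix $\eta>0$ with $2+2\eta<\alpha'$. Rosenthal's inequality gives
\begin{equation}\label{eq:tail}
\sum_y|p^L_\tau(y)|\,\bigl(1+\|y-\tau v\|^2/(1+\tau)\bigr)^{1+\eta}\leq C .
\end{equation}
The centered sum of the remaining jumps, divided by $L$, has bounded exponential
moments, because $\tau\leq L^2$. Hence the total variation of $p^L_\tau$ on
$\{\|y-\tau v\|>T^{1-\delta/2}\}$ is smaller than any power of $1/T$. We discard this
region.

\medskip\noindent\emph{Step 5: The case $s=av$.}
If $|\tau-an|\geq an/2$, then $\|x-\tau v\|\geq cT$, and~\eqref{eq:jumps} gives
$|p_\tau(x)|\leq CTL^{-\alpha}$. These values of $\tau$ contribute
$O(n^{2-(1-\delta)\alpha})=o(n^{-(d-1)/2})$. For the others, since $\Phi$ is $C^2$, two
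integrations by parts give
\[
|p_\tau(x)|\leq C\tau^{-d/2}\bigl(1+\|x-\tau v\|^2/\tau\bigr)^{-1}.
\]
For $\tau=an+r\sqrt n$, the quantity $n^{d/2}p_\tau(x)$ converges to the density at
$-rv$ of the centered Gaussian law with covariance $aQ'$. Dominated convergence in $r$
gives $\kappa=(d-1)/2$.

\medskip\noindent\emph{Step 6: The other cases.}
Now $b>0$, the vectors $v$ and $s'$ are linearly independent, and
$\|x-\tau v\|\geq cT$ for all $\tau\geq0$. Only the term with one big jump remains
in~\eqref{eq:jumps}, and we must evaluate
\[
\int_0^\infty\tau\,S_\tau\,d\tau,\qquad
S_\tau=\sum_{\|y-\tau v\|\leq T^{1-\delta/2}}p_\tau^L(y)\,\varpi(x-y).
\]
Choose $\xi\in\Rd$ with $\xi\cdot s'=0$ and $\xi\cdot v=1$. In this sum, \eqref{eq:j}
gives $\varpi(x-y)\leq CT^{-\alpha}\exp(-c(\xi\cdot(x-y))^2/T)$, where
$\xi\cdot(x-y)=an-\tau-\xi\cdot(y-\tau v)+O(1)$. Together with~\eqref{eq:tail}, this
yields
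\begin{equation}\label{eq:dom}
|S_\tau|\leq CT^{-\alpha}\min\bigl\{1,\,T/(\tau-an)^2\bigr\}^{1+\eta}.
\end{equation}
Put $\tau=an+r\sqrt n$. Under $p_\tau^L$, the vector $(y-\tau v)/\sqrt n$ converges
weakly to a centered Gaussian vector $\mathcal N$ with covariance $aQ'$. Indeed, the
Fourier transforms converge, and~\eqref{eq:tail} gives tightness. Expanding $\rho$ to
second order around $bns'$, we find
\[
n^\alpha S_\tau\longrightarrow S(r):=c_0\;\mathbb E\exp\Bigl(-\frac1{2b}\,
(rv+\mathcal N)\cdot\nabla^2\rho(s')\,(rv+\mathcal N)\Bigr)>0 .
\]
The bound~\eqref{eq:dom} justifies dominated convergence in $r$. The integral is
therefore equivalent to $a\,n^{3/2-\alpha}\int_{\mathbb R}S(r)\,dr$ if $a>0$, and to
$n^{1-\alpha}\int_0^\infty rS(r)\,dr$ if $a=0$.
\end{proof}

\end{document}
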